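# A Spectral Form of Larsen's Alternative

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Let $G$ denote one of the compact groups $\mathrm{SU}(d)$, $\mathrm{SO}(d)$, $\mathrm{Sp}(d)$, and let $V=\mathbb C^d$ be its standard representation. The moments of the Sato–Tate measure of a closed subgroup count its invariants in tensor powers. Larsen [12, §3] found that the fourth moment very nearly determines all the others. If a closed subgroup has no more invariants than $G$ in $\mathrm{End}(V\otimes V)$, then it is finite or equal to $G$. (For the unitary case, see [10].) Thus, in the absence of discreteness, one moment forces the Gaussian law in the limit $d\to\infty$.

A subgroup is usually given by generators, and one would like to know how quickly words in them obey this law. Let $\nu$ be a symmetric Borel probability measure on $G$. Its *gap* in an irreducible representation $\pi$ is the least eigenvalue of $1-\pi(\nu)$, where $\pi(\nu)=\int\pi\,d\nu$. The *degree* of $\pi$ is the least $n$ such that $\pi$ occurs in a tensor product of $n$ factors $V$ or $V^*$. We write

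- $\lambda(\nu)$ for the least gap in a non-trivial constituent of $\mathrm{End}(V\otimes V)$;
- $\gamma_k(\nu)$ for the least gap in a non-trivial irreducible representation of degree at most $k$.

Larsen's alternative says that if $\lambda(\nu)>0$ and the support of $\nu$ generates an infinite group, then every $\gamma_k(\nu)$ is positive. It gives no lower bound.

To obtain a bound we must measure the failure of discreteness. Put
$$\sigma(u)=1-\frac{|\mathrm{tr}\,u|^2}{d^2},\qquad \sigma_0=10^{-10},\qquad \beta(\nu)=\int_{\sigma(u)\le\sigma_0}\sigma(u)\,d\nu(u).$$
Thus $\beta$ detects elements which are near a scalar, without being scalar, in the normalized Hilbert–Schmidt norm. They need not be near a scalar in operator norm; in large dimension, any element which moves only a subspace of bounded dimension qualifies. Set
$$\Lambda(\nu)=\begin{cases}\lambda(\nu)&\text{if $\sigma\le\sigma_0$ on the support of $\nu$,}\\ \lambda(\nu)\beta(\nu)&\text{otherwise.}\end{cases}$$
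Our main result, Theorem (5.2), is that there are absolute constants $c,A>0$ such that
$$\boxed{\ \gamma_k(\nu)\ \ge\ \frac{c\,\Lambda(\nu)}{\min(k,\ \log dk)^{A}}\ }$$
for all $d\ge10$, all $k\ge2$ and all symmetric $\nu$. For fixed $k$ the loss is independent of the dimension, and in all cases it is at most polylogarithmic. The measure may be finitely supported, and no arithmetic or locality condition is imposed. In the language of [9], a tensor product expander of order two which is not uniformly discrete is an expander of every order.

We give two consequences. The trace of a random word is asymptotically Gaussian once its length is large compared to $\Lambda^{-1}\log d$. Moreover, words of length $\Lambda^{-1}d^2\,\mathrm{polylog}(d/\epsilon)$ are $\epsilon$-dense in $G$. This is a Solovay–Kitaev theorem with the correct power of the dimension.

Neither factor in $\Lambda$ can be omitted. We have $\gamma_k\le\lambda$ for $k\ge4$, and the uniform measure on a finite group with the same fourth moment as $G$ has $\lambda=1$ but $\gamma_k=0$ for large $k$. Guralnick and Tiep [6] showed that the eighth moment excludes these finite groups. We do not prove a quantitative form of their theorem, and we have not optimized $\sigma_0$ or $A$.

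The first section starts from an almost invariant vector and finds an element, at a fixed small distance from the scalars, which almost fixes it. The second shows that random conjugates of this element double the range of degrees in which a measure expands, at the cost of a bounded factor in length. This gives the loss $k^A$. The third section produces elements at all smaller scales. The fourth bounds the fourth moment of the weights of an arbitrary irreducible representation. In the fifth we combine these to obtain the logarithmic loss, and then prove the theorems.

The closest earlier result is that of Varjú [16]. For a fixed compact connected semisimple group, it bounds the gap in high degree in terms of the gap up to a fixed degree, with a polylogarithmic loss. It needs no factor $\beta$, but both the constant and the initial degree depend on the group. In the explicit version of Słowik and Sawicki [14], the initial degree is of order at least $d^{5/2}$. Bounds with good dependence on $d$ are known for particular walks, such as random quantum circuits [3, 4, 5], random Pauli rotations [3, 7], and the Clifford group with an extra gate [8]. For several of these walks they are sharper than ours, but their proofs use the structure of the walk.

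Several ideas are borrowed. Descent by commutators is due to Solovay and Kitaev [11]. Commutators with random conjugates were used for permutations in [2], and their contraction for free unitaries appears in [1]. The Casimir operator is used to bound a gap in [7]. The weighted norm in §2 is one of the quantum $\chi^2$-norms of [15], and the integration by parts in §4 is familiar from fourth moment theorems [13].

## §1. Random Walks and Length Functions

**(1.1)** Throughout, $d\ge10$. The letters $c,C,A$ denote positive absolute constants whose values may change. On any finite-dimensional Hilbert space, $\tau$ is the normalized trace, $\|X\|_2=\tau(X^*X)^{1/2}$, and $\|X\|$ is the operator norm. We write $X_g=gXg^{-1}$, and $dg$ denotes Haar probability measure. Since
$$\sigma(u)=\|u-\tau(u)\|_2^2=\tfrac12\|u\otimes\bar u-1\|_2^2,$$
the function $\sqrt\sigma$ is subadditive and invariant under inversion and conjugation.

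The representation $\mathrm{End}\,V$ is the sum of the scalars $U_0$, the adjoint representation $U_1$ and, except for $\mathrm{SU}(d)$, one further irreducible $U_2$. These are pairwise non-isomorphic, and $\dim U_i\ge d^2/3$ for $i\ge1$. Let $\phi_i$ be the character of $U_i$ divided by its dimension. It is real.

*Lemma* **(1.2)** *For $i\ge1$ and $u\in G$, we have $\sigma(u)/2\le1-\phi_i(u)\le3\sigma(u)$.*

**Proof.** We have $\sum_{i\ge1}(\dim U_i)(1-\phi_i(u))=d^2\sigma(u)$. This gives the upper bound, and settles the unitary case. In the other cases the two summands are
$$\tfrac12\bigl(d^2\sigma(u)\pm(d-\mathrm{tr}\,u^2)\bigr).$$
The eigenvalues $e^{i\theta_j}$ of $u$ are then stable under complex conjugation, so
$$0\le d-\mathrm{tr}\,u^2=2\sum_j\sin^2\theta_j\le2d\sigma(u).$$
As $\dim U_i\le d(d+1)/2$, we get $1-\phi_i(u)\ge\sigma(u)(d-2)/(d+1)$. ∎

**(1.3)** Let $\nu_t=e^{-t}\sum_{n\ge0}t^n\nu^{*n}/n!$ be the law of the walk in continuous time. If the gap of $\nu$ in $\pi$ is $\gamma$, then $\|\pi(\nu_t)\|=e^{-t\gamma}$.

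Let $f$ be a linear combination of matrix coefficients of $\mathrm{End}(V^{\otimes j})$, and suppose that $\nu$ has gap at least $\gamma$ in each non-trivial constituent of this space. By the Peter–Weyl theorem and Cauchy–Schwarz,
$$\Bigl|\int f\,d\nu_t-\int f\,dg\Bigr|\le d^{2j}e^{-t\gamma}\sup|f|,\tag{1.3.1}$$
because the squares of the dimensions of the distinct constituents sum to at most $d^{4j}$.

**(1.4)** The following notation is in force through (5.1). Fix $\nu$ with $\Lambda=\Lambda(\nu)>0$, a non-trivial irreducible representation $\pi$, a unit vector $v$ in it, and $\varepsilon>0$ such that
$$\langle v,(1-\pi(\nu))v\rangle\le\varepsilon.$$
Put
$$N(u)=\|\pi(u)v-v\|,\qquad \eta=(\varepsilon/\Lambda)^{1/2}.$$
Our task is to bound $\eta$ from below. The function $N$ is subadditive and invariant under inversion. Since $1-e^{-x}\le x$ and $\Lambda\le\lambda$,
$$\int N^2\,d\nu_t\le2t\varepsilon\le2t\lambda\eta^2.\tag{1.4.1}$$

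*Proposition* **(1.5)** *There exists $w\in G$ with $\sigma_0/4\le\sigma(w)\le\sigma_0$ and $N(w)\le C\eta$.*

**Proof.** We first construct a walk $(x_s,y_s)$ on $G\times G$, starting at $(1,1)$, and a time $t$, such that $z_s=x_sy_s^{-1}$ satisfies
$$\mathbb E\,\phi_1(z_t)\le e^{-2}.\tag{1.5.1}$$
If $\sigma\le\sigma_0$ on the support of $\nu$, let $x_s$ be the $\nu$-walk, $y_s=1$, and $t=2/\lambda$.

Otherwise let $\nu'$ be the restriction of $\nu$ to $\{\sigma\le\sigma_0\}$. Multiply on the left by $(g,g)$ at rate $\lambda^{-1}d\nu(g)$, and by $(u,1)$ at rate $d\nu'(u)$. These moves send $z$ to $gzg^{-1}$ and to $uz$ respectively. Hence
$$\mathbb E\,\phi_1(z_t)=\langle1,e^{-t(L+M)}1\rangle,$$
with the inner product taken in $\mathrm{End}\,U_1$. Here $L$ is $\lambda^{-1}$ times the identity minus the $\nu$-average of conjugation, and $M$ is left multiplication by $\int(1-\mathrm{Ad}\,u)\,d\nu'(u)$.

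The operator $L$ kills the scalars and is at least $1$ on their orthogonal complement. Also $0\le M\le2$, and $\langle1,M1\rangle\ge\beta/2$ by (1.2). For $X=\alpha+X'$ with $\tau(X')=0$, it follows that
$$\langle X,MX\rangle\ge\beta|\alpha|^2/4-2\|X'\|_2^2.$$
So $L+M\ge L+M/4\ge\beta/16$, and $t=32/\beta$ gives (1.5.1).

In both cases, the argument for (1.4.1) bounds $\mathbb E\,N(x_s)^2$ and $\mathbb E\,N(y_s)^2$ by $C\eta^2$ for $s\le t$. In the second case we use that $\nu'\le\nu$ and $\lambda\le2$. Choose $r=C\eta$ so that each of the events $N(x_s)>r$ and $N(y_s)>r$ has probability at most $1/10$, for every $s\le t$.

If $N(x_s)$ first exceeds $2r$ at some time $s\le t$, the strong Markov property shows that $N(x_t)>r$ with conditional probability at least $9/10$. Thus $\sup_{s\le t}N(x_s)>2r$ has probability at most $1/9$, and likewise for $y$. With probability at least $7/9$, therefore, all the $z_s$ and all the jumps of $x$ up to time $t$ satisfy $N\le4r$.

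Suppose no element with $N\le4r$ has $\sigma\in[\sigma_0/4,\sigma_0]$. On the event just described, each move $z\mapsto uz$ has $\sigma(u)<\sigma_0/4$. If also $\sigma(z)<\sigma_0/4$, subadditivity gives $\sigma(uz)<\sigma_0$, and hence $\sigma(uz)<\sigma_0/4$. By induction $\sigma(z_t)<\sigma_0/4$ on this event. Then (1.2) gives
$$\mathbb E\,\phi_1(z_t)\ge\tfrac79(1-\sigma_0)-\tfrac29>\tfrac12,$$
contrary to (1.5.1). ∎

We fix such an element $w$.

## §2. Doubling the Degree

In this section $\sigma=\sigma(w)$, $\delta_m=(\sigma/8)^m$ and $C_0=100/\sigma_0$.

**(2.1)** Let $E$ be an irreducible representation of degree $n\ge1$, embedded in $V_1\otimes\cdots\otimes V_n$ with each $V_i$ equal to $V$ or $V^*$. Since $n$ is minimal, every invariant contraction of two factors vanishes on $E$. For $I\subset\{1,\ldots,n\}$, put $V_I=\bigotimes_{i\in I}V_i$. Operators on $V_I$ are extended by the identity on the other factors.

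*Lemma* **(2.2)** *Suppose $|I|\le m$ and $d\ge2(2m)^m$. Let $X=\bigotimes_{i\in I}X_i$, with $X_i\in\mathrm{End}\,V_i$. Then for $y\in E$ with $\|y\|\le1$,*
$$\Bigl|\int\langle y,X_gy\rangle\,dg-\|y\|^2\prod_{i\in I}\tau(X_i)\Bigr|\le\frac{4(2m)^m}{d}\|X\|.$$

**Proof.** Put $j=|I|$. Since $d>2j$, the first fundamental theorem of invariant theory [17] says that $\mathrm{End}_G(V_I)$ is spanned by the operators $D$ attached to pairings of the $2j$ tensor indices. In the unitary case only pairings of $V$ with $V^*$ are allowed. Their number $J$ is at most $(2m)^m$. Counting closed loops gives
$$\tau(D^*D)=1,\qquad|\tau(D^*D')|\le1/d\quad(D\ne D'),\qquad|\tau(D^*X)|\le\|X\|/d\quad(D\ne1).$$

The average $\int X_g\,dg$ is the orthogonal projection of $X$ to this span. The Gram matrix differs from the identity by at most $J/d\le1/2$ as an operator on $\ell^1$. Inverting it, we find
$$\int X_g\,dg=\tau(X)+\sum_Db_DD,\qquad\sum_D|b_D|\le4J\|X\|/d.$$
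Each $D$ is either a permutation of the factors, of norm $1$, or factors through a contraction and kills $y$. ∎

*Proposition* **(2.3)** *Let $m\ge2$ and $d\ge(C_0m)^m$. Let $\kappa$ be a symmetric probability measure which acts with norm at most $\delta_m$ on every non-trivial constituent of $\mathrm{End}(V^{\otimes m})$. Let $\mu$ be the law of $gw^{\pm1}g^{-1}$, where $g$ has law $\kappa$ and the sign is independent and uniform. Then on every irreducible $E$ of degree $n$, with $1\le n\le4m$, the measure $\xi=\kappa*\mu*\kappa$ acts with norm at most*
$$(1-\sigma)^{n/2}+10^{1-m}\sigma.$$

**Proof.** Write $\delta=\delta_m$. Let $x\in E$ be a unit eigenvector of $\xi$ whose eigenvalue $\theta$ has maximal absolute value. We may assume $\theta^2\ge2\delta$, since $\sqrt{2\delta}\le(1-\sigma)^{2m}$. Put $y=\int gx\,d\kappa(g)$. Then $\|y\|\le1$ and
$$\theta=\mathrm{Re}\int\langle y,w_gy\rangle\,d\kappa(g).\tag{2.3.1}$$

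We first show that on any $m$ factors, $y$ cannot distinguish $\kappa$ from Haar measure. Fix $I$ with $|I|\le m$. Let $\rho$ and $\rho'$ be the positive operators on $V_I$ obtained from $xx^*$ and $yy^*$ by taking the trace over the other factors. Put $\omega=\int\rho_g\,dg$. It has trace $1$ and commutes with $G$, and its range contains that of every $\rho_g$.

By Cauchy–Schwarz, $(\mathbb Ez)(\mathbb Ez)^*\le\mathbb E\,zz^*$ for any random vector $z$. Hence
$$\theta^2\rho\le\int\rho_g\,d\xi(g),\qquad\rho'\le\int\rho_g\,d\kappa(g).\tag{2.3.2}$$
For operators on the range of $\omega$, define
$$|Y|_\omega=\|\omega^{-1/4}Y\omega^{-1/4}\|_{\rm HS},$$
using the unnormalized Hilbert–Schmidt norm. This Hilbert norm is $G$-invariant and monotone on positive operators, and $|\omega|_\omega=1$. Both $\kappa$ and $\xi$ contract the orthogonal complement of the invariants by a factor $\delta$. So (2.3.2) gives $\theta^2|\rho|_\omega\le1+\delta|\rho|_\omega$, whence
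$$|\rho|_\omega\le1/\delta,\qquad|\rho'|_\omega\le1+\delta|\rho|_\omega\le2.$$

Hölder's inequality gives $\|\omega^{1/4}X\omega^{1/4}\|_{\rm HS}\le\|X\|$, so $|\mathrm{tr}(XY)|\le\|X\|\,|Y|_\omega$. Therefore, for $X\in\mathrm{End}\,V_I$,
$$\Bigl|\int\langle y,X_gy\rangle\,d\kappa(g)-\int\langle y,X_gy\rangle\,dg\Bigr|\le2\delta\|X\|.$$
Both $2\delta$ and $4(2m)^m/d$ are at most $\frac12(\sigma/4)^m$. By (2.2), every product operator $X=\bigotimes_{i\in I}X_i$ with $|I|\le m$ thus satisfies
$$\Bigl|\int\langle y,X_gy\rangle\,d\kappa(g)-\|y\|^2\prod_{i\in I}\tau(X_i)\Bigr|\le(\sigma/4)^m\|X\|.\tag{2.3.3}$$

Now write the action of $w$ on $V_i$ as $\tau_i+Y_i$, where $\tau_i$ is its normalized trace. The operator $Y_i$ is normal, and
$$|\tau_i|^2=1-\sigma,\qquad\tau(Y_i)=0,\qquad\tau(Y_i^*Y_i)=\sigma,\qquad\|Y_i\|\le2.$$
Expand $\bigotimes_i(\tau_i+Y_i)$ in (2.3.1), writing $Y_I=\bigotimes_{i\in I}Y_i$. The empty set contributes at most $(1-\sigma)^{n/2}$. We claim that for every non-empty $I$,
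$$\Bigl|\int\langle y,(Y_I)_gy\rangle\,d\kappa(g)\Bigr|\le2^{|I|}\sigma^{(m+1)/2}.\tag{2.3.4}$$

For $|I|\le m$ this follows from (2.3.3). If $|I|>m$, choose $I'\subset I$ of size $m$ and $i\in I\setminus I'$. The integrand has absolute value at most
$$2^{|I|-m-1}\,\|(Y_{I'}^*)_gy\|\,\|(Y_i)_gy\|.$$
By (2.3.3), the mean squares of the two norms are at most $2\sigma^m$ and $2\sigma$. Cauchy–Schwarz now gives (2.3.4).

The non-empty sets therefore contribute at most
$$3^n\sigma^{(m+1)/2}\le81^m\sigma^{(m+1)/2}\le\sigma\,(81^2\sqrt\sigma)^{m-1}\le10^{1-m}\sigma.\qquad∎$$

*Proposition* **(2.4)** *If $\pi$ has degree at most $k$, where $k\ge2$ and $d\ge(C_0k)^k$, then $\eta\ge ck^{-A}$.*

**Proof.** As $\sigma\in[\sigma_0/4,\sigma_0]$, there is an absolute integer $R$ with $(1-\sigma/3)^R\le(\sigma/8)^4$. Put $\kappa_2=\nu_t$, where $t=\lambda^{-1}\log(1/\delta_2)$. Given $\kappa_m$, form $\xi_m$ as in (2.3) and put $\kappa_{2m}=\xi_m^{*R}$. Stop at the first $m\ge4$ with $2m\ge k$. The hypothesis on $d$ covers every use of (2.3) below.

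We claim that for $m\ge4$, the measure $\kappa_m$ has norm at most $\delta_m$ on all non-trivial irreducibles of degree at most $2m$. These include the non-trivial constituents of $\mathrm{End}(V^{\otimes m})$.

The measure $\kappa_2$ satisfies the hypothesis of (2.3) with $m=2$. So $\xi_2$ has norm at most $1-\sigma/3$ in degrees $1,\ldots,8$, and the claim holds for $m=4$.

Assume the claim for $m$. In degrees $1,\ldots,2m$, the norm of $\xi_m$ is at most $\delta_m^2=\delta_{2m}$. In degrees $2m+1,\ldots,4m$, it is at most
$$(1-\sigma)^m+10^{1-m}\sigma\le(1-\sigma/2)^m,$$
whose $R$th power is at most $\delta_{2m}$. This proves the claim for $2m$.

Let $a_m=\int N\,d\kappa_m$. By (1.4.1), $a_2\le C\eta$, and by subadditivity,
$$a_{2m}\le R\,(4a_m+N(w)).$$
Hence $a_m\le Cm^A\eta$. For the last value of $m$, which is at most $2k$,
$$a_m\ge\|v-\pi(\kappa_m)v\|\ge1-\delta_m\ge\tfrac12.\qquad∎$$

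## §3. Commutators with Random Conjugates

The preceding argument requires $d$ to be large in terms of $k$. For the remaining range we need elements much nearer the identity than $w$.

*Lemma* **(3.1)** *Let $a,b\in G$ with $\sigma(a),\sigma(b)\in(0,1/5]$, and put $s=\sigma(a)\sigma(b)$. There exists $u\in G$ such that*
$$s/3\le\sigma(u)\le\|u-1\|_2^2\le400s,\qquad\tau(|u-1|^4)\le Cs\,(\sigma(a)+\sigma(b)),$$
$$N(u)\le2N(a)+2N(b)+C\eta\log(d/s).$$

**Proof.** We take $u=ab_ga^{-1}b_g^{-1}$ for a suitable $g$. Put
$$a'=a-\tau(a),\qquad b'=b-\tau(b),\qquad P=a'^*a',\qquad B=b'^*b'.$$
Then $\tau(P)=\sigma(a)$ and $\tau(P^2)\le\min(4\sigma(a),\,d\sigma(a)^2)$, and likewise for $B$. Consider the following functions of $g$:
$$Z=\|ab_g-b_ga\|_2^2=\|u-1\|_2^2,\qquad W=\tau(PB_g),\qquad Q=\tau(PB_gPB_g).$$
We have $ab_g-b_ga=a'b'_g-b'_ga'$, and $a',b'$ are normal. The triangle inequality for the Schatten norms gives
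$$Z\le4W,\qquad\tau(|u-1|^4)\le16Q.$$

Next, $\tau(ub_g)=\tau(b)$, so
$$\tau(b)(1-\tau(u))=\tau\bigl((u-\tau(u))b'_g\bigr).$$
Since $\sigma(b)\le1/5$, Cauchy–Schwarz yields $|1-\tau(u)|^2\le\sigma(u)/4$. As $Z=\sigma(u)+|1-\tau(u)|^2$, we obtain
$$\tfrac45Z\le\sigma(u)\le Z.\tag{3.1.1}$$

Let $T$ be a positive operator on $\mathrm{End}\,V$, and let $p_i$ be the projection to $U_i$. Schur's lemma gives
$$\int\langle X_g,TX_g\rangle\,dg=\sum_{i\ge0}\|p_iX\|_2^2\,\frac{\mathrm{tr}(Tp_i)}{\dim U_i}.$$
We apply this three times.

- With $T=2-\mathrm{Ad}\,a-\mathrm{Ad}\,a^{-1}$ and $X=b$, Lemma (1.2) gives $\int Z\,dg\ge s$.
- With $TY=\tau(PY)P$ and $X=B$, we get $\int W^2\,dg\le s^2+3\tau(P^2)\tau(B^2)/d^2\le4s^2$.
- With $TY=PYP$, which has trace $d^2\sigma(a)^2$, and $X=B$, we get
$$\int Q\,dg\le\sigma(b)^2\tau(P^2)+3\sigma(a)^2\tau(B^2)\le12s\,(\sigma(a)+\sigma(b)).$$

The functions $Z$, $W^2$ and $Q$ are absolutely bounded combinations of matrix coefficients of $\mathrm{End}(V\otimes V)$. Let $g$ have law $\nu_t$, with $t=C\lambda^{-1}\log(d/s)$. By (1.3.1), their means differ from the Haar means by at most $s^2/20$. In particular $\mathbb EZ\ge0.9s$ and $\mathbb EZ^2\le65s^2$. By Cauchy–Schwarz,
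$$\mathbb P(Z\ge0.45s)\ge0.45^2/65>1/400.$$
By Markov's inequality and (1.4.1), each of the events
$$Z>400s,\qquad Q>Cs\,(\sigma(a)+\sigma(b)),\qquad N(g)>C\eta\log(d/s)$$
has probability less than $1/2000$. Choose $g$ with $Z\ge0.45s$ outside these three events. The lemma follows from (3.1.1) and the subadditivity of $N$. ∎

*Lemma* **(3.2)** *Put $c_0=\sigma_0/12$. For $0<\delta\le\sigma_0$, there exists $a\in G$ with $c_0\delta\le\sigma(a)\le\delta$ and $N(a)\le C\eta\log^A(d/\delta)$.*

**Proof.** Applying (3.1) with $b=w$ multiplies $\sigma(a)$ by a factor in $[c_0,1/2]$. So an element with $c_0\delta\le\sigma(a)\le\min(C\delta,1/5)$ can be brought into the required range in a bounded number of steps. Altogether these steps replace $N(a)$ by at most $CN(a)+C\eta\log(d/\delta)$.

If $\delta$ exceeds a sufficiently small absolute constant, we start from $w$. Otherwise, suppose we have a solution $a_1$ for $\delta'=2\sqrt\delta/c_0$. Applying (3.1) to the pair $(a_1,a_1)$ gives an element with $\sigma\in[\delta,C\delta]$. We start from this element, and obtain a solution $a$ with
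$$N(a)\le CN(a_1)+C\eta\log(d/\delta).$$
Since $\delta'\ge\sqrt\delta$, the depth of the recursion is at most $\log_2\log(1/\delta)$. ∎

Let $\mathfrak h=i\,\mathrm{Lie}(G)$, a real vector space of traceless Hermitian matrices.

*Proposition* **(3.3)** *For $0<\delta\le\sigma_0^2$, there exist $H\in\mathfrak h$ and a central element $\zeta\in G$ such that*
$$\|H\|\le7,\qquad c\delta\le\tau(H^2)\le C\delta,\qquad\tau(H^4)\le C\delta^{3/2},\qquad N(\zeta e^{iH})\le C\eta\log^A(d/\delta).$$

**Proof.** Take $a$ from (3.2) at scale $\sqrt\delta$, and apply (3.1) to $(a,a)$ to obtain $u$. Write $u=e^{iH'}$, where the eigenvalues of $H'$ are arguments of least absolute value. In the orthogonal and symplectic cases we can choose $H'\in\mathfrak h$, by working in a maximal torus.

Put $H=H'-\tau(H')$ and $\zeta=e^{i\tau(H')}$. Then $\zeta=ue^{-iH}$ is a scalar in $G$. The upper bounds follow from $|H'|\le2|u-1|$. The lower bound follows from $\tau(H^2)\ge\|u-\zeta\|_2^2\ge\sigma(u)$. ∎

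## §4. The Fourth Moment of the Weights

This section does not involve $\nu$.

**(4.1)** Let $(X_b)$ be an orthonormal basis of $\mathfrak h$ for the form $\mathrm{tr}(XY)$. Write $\dot\pi$ for the derived representation, extended complex linearly. The Casimir operator $\sum_b\dot\pi(X_b)^2$ is the scalar
$$C_\pi=\langle\varpi,\varpi+2\varrho\rangle,$$
where $\varpi$ is the highest weight and $\varrho$ the half sum of the positive roots. We have $C_V=(\dim G)/d\in[d/3,d]$.

Put $c_\pi=C_\pi/C_V$. If $\pi$ is non-trivial of degree at most $k$, then
$$1\le c_\pi\le k^2,\qquad\tau(\dot\pi(H))=0,\qquad\tau(\dot\pi(H)^2)=c_\pi\tau(H^2)\quad(H\in\mathfrak h).\tag{4.1.1}$$
The lower bound holds because $C_\pi$ increases on adding a dominant weight, and for $d\ge10$ no fundamental weight has a smaller Casimir eigenvalue than $V$. The upper bound follows from $(\sum_{i\le n}Y_i)^2\le n\sum Y_i^2$ for commuting Hermitian operators. The identities follow from the simplicity of the Lie algebra.

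*Proposition* **(4.2)** *For every non-trivial irreducible $\pi$ and every $H\in\mathfrak h$,*
$$\tau(\dot\pi(H)^4)\le C\bigl(c_\pi^2\,\tau(H^2)^2+c_\pi\,\tau(H^4)\bigr).$$

**Proof.** Put $F=\dot\pi(H)$, $F_b=\dot\pi(i[X_b,H])$ and $\Gamma=\sum_bF_b^2$. We have $\sum_b[X_b,[X_b,H]]=C_{\rm ad}H$, with $C_{\rm ad}\ge C_V$. Moving one commutator across the trace gives
$$C_{\rm ad}\,\tau(F^4)=\sum_b\tau\bigl((F_bF^2+FF_bF+F^2F_b)F_b\bigr)\le3\tau(F^2\Gamma).$$
By Cauchy–Schwarz,
$$\tau(F^4)\le9\|\Gamma\|_2^2/C_V^2.\tag{4.2.1}$$

Now $\Gamma=\sum_{b,e}q_{be}\dot\pi(X_b)\dot\pi(X_e)$, where $(q_{be})$ is the matrix of the quadratic form $\|[X,H]\|_{\rm HS}^2$ on $\mathfrak h$. This form is at most $4\,\mathrm{tr}(H^2X^2)$. Hence
$$0\le\Gamma\le2\Psi(H^2)+2\Psi'(H^2),\tag{4.2.2}$$
where
$$\Psi(M)=\sum_{b,e}\mathrm{tr}(MX_bX_e)\,\dot\pi(X_b)\dot\pi(X_e),$$
and $\Psi'$ is defined with $\mathrm{tr}(MX_eX_b)$ instead. Up to transposing $M$, the map $\Psi'$ is obtained from $\Psi$ by replacing $V$ with $V^*$. So it suffices to estimate $\Psi$.

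Let $\Omega=\sum_bX_b\otimes\dot\pi(X_b)$. Then $\Psi(M)$ is the partial trace over $V$ of $(M\otimes1)\Omega^2$. Each constituent of $V\otimes\pi$ has highest weight $\varpi+\alpha$ for some weight $\alpha$ of $V$, and $\Omega$ acts on it by
$$\langle\varpi+\varrho,\alpha\rangle+\tfrac12(|\alpha|^2-C_V).$$
Here $|\alpha|\le1$, $|\varpi|^2\le C_\pi$ and $|\langle\varrho,\alpha\rangle|\le C_V/2$. Thus $\|\Omega\|\le\sqrt{C_\pi}+C_V$. Summing over matrix units,
$$\sum_{i,j}\|\Psi(e_{ij})\|_2^2=(\mathrm{tr}\otimes\tau)(\Omega^4)\le\|\Omega\|^2(\mathrm{tr}\otimes\tau)(\Omega^2)=\|\Omega\|^2C_\pi.$$

The map $\Psi$ is equivariant, so $\Psi^*\Psi$ is scalar on each $U_i$. For traceless $M$, therefore,
$$\|\Psi(M)\|_2^2\le3d^{-2}\|\Omega\|^2C_\pi\,\mathrm{tr}(M^*M).$$
Apply this to $M=H^2-\tau(H^2)$. Since $\Psi(1)=C_\pi$, we obtain
$$\frac{\|\Psi(H^2)\|_2^2}{C_V^2}\le C\Bigl(c_\pi^2\tau(H^2)^2+\Bigl(\frac{c_\pi^2}{d}+c_\pi\Bigr)\tau(H^4)\Bigr).$$
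Finally $\tau(H^4)\le d\,\tau(H^2)^2$. The proposition follows from (4.2.1) and (4.2.2). ∎

## §5. Spectral Gaps for the Classical Groups

*Proposition* **(5.1)** *In the notation of (1.4), if $\pi$ has degree at most $k$, then $\eta\ge c(\log dk)^{-A}$.*

**Proof.** Let $\delta_*$ be a small absolute constant, to be fixed below. Apply (3.3) with $\delta=\delta_*/c_\pi$, and put $a=\zeta e^{iH}$. By (4.1.1) and (4.2),
$$\tau(\dot\pi(H))=0,\qquad\tau(\dot\pi(H)^2)\ge c\delta_*,\qquad\tau(\dot\pi(H)^4)\le C\delta_*^{3/2},\tag{5.1.1}$$
with constants independent of $\delta_*$.

Draw $g$ from $\nu_t$, and then draw an eigenvalue $S$ of $\dot\pi(H_g)$ from the spectral measure of $v$. Thus $|S|\le7k$. Let $S'$ be an independent copy of $S$. Since $\zeta$ acts by a scalar of absolute value $1$,
$$\begin{aligned}\int N(a_g)^2\,d\nu_t(g)&\ge2-2|\mathbb Ee^{iS}|\ge1-|\mathbb Ee^{iS}|^2\\&=\mathbb E\bigl(1-\cos(S-S')\bigr)\ge\mathrm{Var}\,S-\tfrac23\,\mathbb ES^4.\end{aligned}\tag{5.1.2}$$
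By (1.4.1), the left side is at most
$$2N(a)^2+16t\Lambda\eta^2.\tag{5.1.3}$$
The moment $\mathbb ES^j$ is the $\nu_t$-mean of $\langle v,\dot\pi(H_g)^jv\rangle$. This is a combination of matrix coefficients of $\mathrm{End}(V^{\otimes j})$, and its Haar mean is $\tau(\dot\pi(H)^j)$.

Suppose first that $k\le8$. Embed $\pi$ as in (2.1), and let $H_i$ be the action of $H$ on the $i$th factor. Then
$$\Bigl(\sum_iH_i\Bigr)^4\le8^3\sum_iH_i^4.$$
The function $\langle v,(H_i^4)_gv\rangle$ is a matrix coefficient of $\mathrm{End}\,V$, with Haar mean $\tau(H^4)\le C\delta_*^{3/2}$. Take $t$ to be a sufficiently large multiple of $\lambda^{-1}\log d$. By (1.3.1) and (5.1.1),
$$\mathrm{Var}\,S\ge c\delta_*,\qquad\mathbb ES^4\le C\delta_*^{3/2}.\tag{5.1.4}$$
For $\delta_*$ small enough, (5.1.2) is bounded below by a positive absolute constant, while (5.1.3) is at most $C\eta^2\log^Ad$. This proves the proposition for $k\le8$. As $\pi$, $v$ and $\varepsilon$ were arbitrary,
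$$\gamma_8(\nu)\ge c\Lambda(\log d)^{-A}.$$

For general $k$, take $t$ to be a sufficiently large multiple of $\gamma_8^{-1}\log dk$. Now (1.3.1) applies directly to the first four moments of $S$, and (5.1.4) follows from (5.1.1). By the bound on $\gamma_8$ and the inequality $c_\pi\le k^2$, the quantity (5.1.3) is at most $C\eta^2(\log dk)^A$. We conclude as before. ∎

*Theorem* **(5.2)** *There are absolute constants $c,A>0$ with the following property. Let $G$ be $\mathrm{SU}(d)$, $\mathrm{SO}(d)$ or $\mathrm{Sp}(d)$, with $d\ge10$, and let $\nu$ be any symmetric probability measure on $G$. Then for all $k\ge2$,*
$$\gamma_k(\nu)\ge\frac{c\,\Lambda(\nu)}{\min(k,\log dk)^A}.$$

**Proof.** We may assume $\Lambda>0$. Choose $\pi$ and $v$ attaining $\gamma_k$, and let $\varepsilon$ decrease to $\gamma_k$ in (1.4). Proposition (5.1) gives $\gamma_k\ge c\Lambda(\log dk)^{-A}$.

If $d\ge(C_0k)^k$, Proposition (2.4) gives $\gamma_k\ge c\Lambda k^{-A}$. If not, then $\log dk\le Ck^2$, and the same bound, with a larger $A$, follows from the first. ∎

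The elements near the scalars need not be among the generators. This gives the result the form of an alternative: a measure with a gap in the fourth tensor power either has a gap in higher degree, or its short words are uniformly discrete on average.

*Theorem* **(5.3)** *Under the same hypotheses, for all $\ell\ge1$ and $k\ge2$,*
$$\gamma_k(\nu)\ge\frac{c\,\lambda(\nu)\,\beta(\nu^{*\ell})}{\ell\,\min(k,\log dk)^A}.$$

**Proof.** Let $\nu''=(\nu+\nu^{*\ell})/2$. For $x\in[-1,1]$ we have $0\le1-x^\ell\le\ell(1-x)$. Hence $\lambda(\nu'')\ge\lambda(\nu)/2$ and $\gamma_k(\nu'')\le\ell\gamma_k(\nu)$. Also $\beta(\nu'')\ge\beta(\nu^{*\ell})/2$. Apply (5.2) to $\nu''$. ∎

*Corollary* **(5.4)** *Let $G=\mathrm{SO}(d)$ or $\mathrm{Sp}(d)$, and let $\nu$ and $t$ vary with $d\to\infty$ so that $t\Lambda(\nu)/\log d\to\infty$. Then the distribution of the trace under $\nu_t$ converges, with all its moments, to $(2\pi)^{-1/2}e^{-x^2/2}\,dx$.*

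**Proof.** The $j$th moment differs from the Haar moment by at most $d^je^{-t\gamma_j}$. For fixed $j$ this tends to zero, since the bound $\gamma_j\ge c\Lambda j^{-A}$ does not involve $d$. For $d>j$ the Haar moment is the Gaussian one [12, (4.2)], and the normal distribution is determined by its moments. ∎

*Corollary* **(5.5)** *Let $0<\epsilon<1$ and $\Lambda(\nu)>0$. Every element of $G$ is within $\epsilon$, in operator norm, of a product of at most*
$$C\,\Lambda(\nu)^{-1}d^2\log^A(d/\epsilon)$$
*elements of the support of $\nu$.*

**Proof.** Put $f(u)=|(1+\tau(u))/2|^{2k}$. This is the normalized character of a representation whose constituents have degree at most $2k$. If $\|u-1\|\ge\epsilon$, then
$$f(u)\le(1-\|u-1\|_2^2/4)^k\le e^{-k\epsilon^2/4d}.$$
If $\|u-1\|\le1/k$, then $f(u)\ge1/4$. Covering the unit ball of $\mathrm{End}\,V$ by $(Ck)^{2d^2}$ balls of radius $1/2k$ shows that
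$$\int f\,dg\ge\tfrac14(Ck)^{-2d^2}.$$
Take $k=\lceil C(d/\epsilon)^4\rceil$, so that $e^{-k\epsilon^2/4d}<\frac12\int f\,dg$.

Let $\mu$ be the $L$th convolution power of the average of $\nu$ and the point mass at $1$. For every $x\in G$,
$$\Bigl|\int f(x^{-1}g)\,d\mu(g)-\int f\,dg\Bigr|\le e^{-L\gamma_{2k}/2}.$$
For $L\ge Cd^2(\log k)/\gamma_{2k}$, the right side is less than $\frac12\int f\,dg$. Then some $g$ in the support of $\mu$ satisfies $\|g-x\|<\epsilon$. Now apply (5.2). ∎

For a generating set of bounded size and small $\epsilon$, a volume count shows that length of order $d^2\log(1/\epsilon)$ is necessary.

*Remark* **(5.6)** Let $\Sigma\subset\mathrm{SU}(4)$ be a finite symmetric set generating a dense subgroup. Let $\nu$ be the law on $\mathrm{SU}(2^n)$, $n\ge4$, of a uniform element of $\Sigma$ applied to a pair of tensor factors drawn from an arbitrary distribution. Then
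$$\gamma_k(\nu)\ge c_\Sigma\,\lambda(\nu)\min(k,\,n+\log k)^{-A},$$
where $c_\Sigma>0$ depends only on $\Sigma$.

To see this, fix a word $u$ of length $\ell$ in $\Sigma$ with $0<\sigma(u)\le\sigma_0$. Let $\mu$ be the law of $u^{\pm1}$ applied to the same random pair. Tensoring with the identity preserves $\sigma$, and $1-\pi(\mu)\le\ell^2|\Sigma|\,(1-\pi(\nu))$ in every unitary representation. Apply (5.2) to $(\nu+\mu)/2$.

*Remark* **(5.7)** Let $\nu$ be Haar measure on an infinite closed subgroup with the same invariants as $G$ in $\mathrm{End}(V\otimes V)$. Then $\lambda=1$ and $\beta>0$. By (5.2) the subgroup fixes no non-zero vector in any non-trivial irreducible representation, so it equals $G$. This is Larsen's alternative. We do not know whether the factor $\beta$ can be removed from (5.2) when $\lambda$ is replaced by $\gamma_8$.
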